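\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}

\def\Z{{\mathbb Z}}
\def\RP{{\mathbb{RP}}}
\def\cC{{\mathcal C}}
\def\fs{{\mathfrak s}}
\def\ft{{\mathfrak t}}
\def\del{{\partial}}
\def\rk{\operatorname{rk}}
\def\tw{\operatorname{tw}}

\begin{document}

\title{Crossing changes, changemakers, and alternating knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that two alternating knots $K$ and $K'$ differ by a crossing change, and that the twist number of $K'$ is at least three times the crossing number of $K$. We prove that every reduced alternating diagram of $K'$ has a crossing whose change produces a mutant of $K$. For the unknot this is McCoy's theorem. When both knots are special, or one is a $(2,n)$-torus knot, we remove the hypothesis on the twist number and find exactly one further kind of crossing change. We also determine which almost alternating diagrams represent non-split alternating links. The proofs carry Greene's changemaker condition from surgeries on $S^3$ to surgeries on an L-space that bounds a sharp 4-manifold.
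\end{abstract}

\maketitle

\section{Introduction}

\subsection{Crossing changes.}
Write $c(K)$ for the crossing number of an alternating knot $K$. Declare two crossings of a reduced alternating diagram equivalent if the corresponding edges of the Tait graph are parallel or form a cut. The number of classes is the {\em twist number} $\tw(K)$. The knot is {\em special} if the Tait graph or its dual is bipartite. Two knots are {\em mutants} if they are related by a possibly empty sequence of Conway mutations.

When do two alternating knots differ by a crossing change? The change may take place in any diagram, so the question is whether it can be found in an alternating one. Torisu and Darcy-Sumners answered it for pairs of 2-bridge knots, using the cyclic surgery theorem \cite{ds,torisu}. McCoy answered it when one knot is trivial: an alternating knot with unknotting number one has an unknotting crossing in every alternating diagram \cite{mccoy}. Recently, McCoy-Park treated unlinkings of special alternating links that attain the signature bound \cite{mp}, and Lee ruled out non-nugatory crossing changes from an alternating knot to itself \cite{lee}. For other pairs there are obstructions, such as Murakami's \cite{murakami}, but we know of no characterization.

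Our first result extends McCoy's theorem from the unknot to an arbitrary alternating target.

\begin{thm}\label{t: main}
Let $K$ and $K'$ be distinct alternating knots with $\tw(K') \geq 3c(K)$. If they differ by a crossing change, then every reduced alternating diagram of $K'$ contains a crossing whose change produces a mutant of $K$.
\end{thm}

\noindent The condition is necessary and sufficient whenever $K$ has no other mutants, for instance when $K$ is 2-bridge.

Some hypothesis is needed, because of the following move. Suppose that a circle meets a diagram in $n$ points, labelled cyclically. Let $t_i$, $i \in \Z/n\Z$, denote a crossing between strands $i$ and $i+1$ in a collar of the circle, all with the same handedness. For $n=4$, {\em rotating a clasp} replaces $t_1^2$ by $t_2^{-2}$. This preserves alternating diagrams, and for example it takes $5_1$ to $5_2$. The full twist $t_1^2t_2t_1^2t_2$ is trivial in the mapping class group of the four-pointed sphere, so
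\begin{equation}\label{e: clasp}
t_2^{-2} = t_1^2 \cdot t_2\, t_1^2\, t_2^{-1}.
\end{equation}
Changing one crossing on the right gives $t_1^2$. Thus rotating a clasp is a crossing change, although not one made in an alternating diagram.

\begin{thm}\label{t: special}
Let $K$ and $K'$ be alternating knots that are not mutants. Assume that both are special, or that $K$ is a $(2,n)$-torus knot or the figure-eight knot. Then some mutant of $K$ and some mutant of $K'$ differ by a crossing change if and only if one of the following holds:
\begin{enumerate}
\item every reduced alternating diagram of one of the knots contains a crossing whose change produces a mutant of the other; or
\item mutants of $K$ and $K'$ have reduced alternating diagrams that differ by rotating a clasp.
\end{enumerate}
\end{thm}

\noindent In case (2) the crossing numbers agree. The two trefoils have signatures $\pm 2$, and a crossing change in an alternating diagram with at most four crossings of a non-trivial knot gives the unknot. Hence:

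\begin{cor}
Let $K$ be a trefoil or the figure-eight knot. A non-trivial alternating knot $K' \ne K$ differs from $K$ by a crossing change if and only if such a change can be made in every reduced alternating diagram of $K'$. \qed
\end{cor}

We do not prove Theorem \ref{t: special} for all pairs of alternating knots. Section \ref{s: conclusion} isolates what is missing.

\subsection{Almost alternating diagrams.}
A diagram is {\em almost alternating} if it results from an alternating diagram by changing one crossing, the {\em dealternator} \cite{adams}. When does it again represent an alternating link? Tsukamoto characterized the almost alternating diagrams of the unknot by a list of simplifying moves \cite{tsukamoto}. One move of a similar kind handles all non-split alternating links.

Let $N$ be a tangle with six ends, and let $\widetilde N$ be the result of turning it over so that end $i$ goes to position $7-i$. Reading words outward from $N$, an {\em overturn} is the replacement
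\begin{equation}\label{e: overturn}
N \cdot t_2t_4t_3t_2 \; \longrightarrow \; \widetilde N \cdot t_6t_3^{-1}t_4^{-1}.
\end{equation}
We allow either handedness and either direction of labelling. This move is an isotopy. Indeed, turning over acts on the six-pointed sphere as the involution $\Delta t_6^{-1}$, where $\Delta = t_2t_4t_3t_2t_4t_3$ is the half twist on strands $2,\dots,5$, and $t_6\Delta^{-1} t_2t_4t_3t_2 = t_6t_3^{-1}t_4^{-1}$. If the first diagram is almost alternating with dealternator $t_3$, then the second is almost alternating with dealternator $t_4^{-1}$, and it has one crossing fewer.

\begin{thm}\label{t: almost}
A connected almost alternating diagram represents a non-split alternating link if and only if it can be made into a connected alternating diagram by a sequence of flypes and overturns, followed by the removal of a nugatory crossing or of a Reidemeister II bigon.
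\end{thm}

\subsection{Changemakers.}
The method comes from Greene's work on L-space surgeries \cite{greene:cabling,greene:braids}. He caps off the trace of a surgery on $S^3$ with a sharp 4-manifold, applies Donaldson's theorem, and deduces from the correction terms that the class of the trace is a {\em changemaker}: a vector in $\Z^n$ whose subset sums fill an interval. McCoy's proof starts from the resulting explicit lattices.

Here the surgery starts from a branched double-cover, and $\Z^n$ gives way to an arbitrary Goeritz lattice. We define changemakers on any lattice and show that L-space surgeries produce them (Section \ref{s: input}). The condition has enough force to simplify an almost alternating diagram (Section \ref{s: almost}) and to locate a crossing (Section \ref{s: crossing}). Neither McCoy's theorem nor Tsukamoto's is used.

\subsection{Conventions.}
Lattices are integral and positive definite, and functionals on them take integer values. All 4-manifolds are smooth, and Floer homology has $\Z/2\Z$ coefficients. We write $\Sigma(L)$ for the branched double-cover of $L$. Graphs are connected unless stated otherwise, and may have loops and parallel edges.

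\section{Input from lattices and Floer homology}\label{s: input}

\subsection{Cut lattices.}
A {\em potential} on a graph $G$ is an integer function $x$ on its vertices, taken modulo constants. An oriented edge $f$ defines the functional $f(x) = x(\text{head}) - x(\text{tail})$. The {\em cut lattice} $\cC(G)$ is the group of potentials with the form $|x|^2 = \sum_f f(x)^2$. We write $1_S$ for the indicator function of a set of vertices, and call $x$ {\em gentle} if $|f(x)| \le 1$ for every edge.

\begin{lem}\label{l: edge}
A non-zero functional $s$ on $\cC(G)$ with $|s(x)| \leq 1$ for all gentle $x$ is an oriented edge.
\end{lem}

\begin{proof}
The incidence matrix is totally unimodular, so the real polytope $\{x : |f(x)| \le 1 \text{ for all } f\}$ has integral vertices. Hence $s$ lies in its polar, the convex hull of the $\pm f$. Regard functionals as vectors indexed by the vertices, with sum zero. Then $s$ has $\ell^1$ norm at most 2, so it is a difference of two basis vectors. It has the same Euclidean length as the non-zero $\pm f$, so it is one of them.
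\end{proof}

We also use discrete midpoint convexity (cf. \cite{murota}). Given integer functions $x,y$ on the vertices, put $x' = \lfloor (x+y)/2 \rfloor$ and $y' = \lceil (x+y)/2 \rceil$. If $g$ is the difference of the values at two vertices, then $g(x')$ and $g(y')$ differ by at most one and have sum $g(x)+g(y)$. Therefore
\begin{equation}\label{e: midpoint}
g(x')^2+g(y')^2 \leq g(x)^2+g(y)^2,
\end{equation}
and $\{g(x'),g(y')\} = \{g(x),g(y)\}$ if $|g(x)-g(y)| \le 1$.

A covector $c$ on a lattice $\Lambda$ is {\em characteristic} if
\[ F_c(x) := |x|^2 - c(x) \]
is always even. Since $|c-2x|^2 = |c|^2+4F_c(x)$, it has minimal norm in $c+2\Lambda$ exactly when $F_c \geq 0$, and we then call it {\em short}. An orientation of $G$ gives a short covector $c = \sum_f f$ on $\cC(G)$, with $F_c(x) = \sum_f f(x)(f(x)-1)$.

\subsection{Sharp 4-manifolds.}
Let $X$ be a positive definite 4-manifold with $H_1(X)=0$ that bounds a rational homology sphere. Its spin$^c$ structures correspond to characteristic covectors $c$ on $H_2(X)$, and
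\[ |c|^2 - b_2(X) \geq 4d(\del X, c) \]
by \cite[Theorem 9.6]{os:absgr}. We call $X$ {\em sharp} if equality holds for every short $c$. This is the notion of \cite{greene:cabling} with the orientation reversed.

\begin{thm}[{\cite[Proposition 3.3 and Theorem 3.4]{os:double}}]
Let $L$ have a connected alternating diagram with Tait graph $G$. For one of the two coloring conventions, which we fix, $\Sigma(L)$ is an L-space that bounds a sharp 4-manifold $X(G)$ with $H_2(X(G)) = \cC(G)$.
\end{thm}

\noindent The mirror image has the dual Tait graph $G^*$, so $\del X(G^*) = -\Sigma(L)$. The lattices $\cC(G)$ and $\cC(G^*)$ are orthogonal complements in $\Z^{E(G)}$. Greene proved that the correction terms of $\Sigma(L)$ determine an alternating link among alternating links up to mutation. We use this as follows.

\begin{thm}[{\cite[Theorem 1.1]{greene:mutation}}]\label{t: mutation}
Two non-split alternating links whose cut lattices agree up to $\Z$ summands are mutants.
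\end{thm}

Now let $X$ be any positive definite 4-manifold with $H_1(X)=0$ and $\del X = \Sigma(L)$, and take the diagram of $L$ to be reduced. By Donaldson's theorem \cite{donaldson}, $H_2(X \cup X(G^*)) \cong \Z^N$. This gives an embedding $\cC(G^*) \subset \Z^N$ whose orthogonal complement is $H_2(X)$. Call the embedding {\em standard} if the coordinates that do not vanish on $\cC(G^*)$ are, up to sign, precisely the edges of $G^*$. In that case
\begin{equation}\label{e: standard}
H_2(X) \cong \cC(G) \oplus \Z^r \quad \text{for some } r \ge 0.
\end{equation}
The next lemma is a version of the rigidity of embeddings in \cite{greene:mutation}.

\begin{lem}\label{l: standard}
If $X$ is sharp, then the embedding is standard.
\end{lem}

\begin{proof}
Let $x \in \cC(G^*)$ be gentle. Orient the edges so that all $f(x) \geq 0$, and let $c$ be the resulting covector. Glue $c$ to a short covector on $X$ with the same boundary spin$^c$ structure. As both pieces are sharp, the result has norm $N$, so it lies in $\{\pm1\}^N$. Summing over the coordinates $g$ of $\Z^N$,
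\[ |x|^2 = c(x) \leq \sum_g |g(x)| \leq \sum_g g(x)^2 = |x|^2. \]
Thus $|g(x)| \le 1$. By Lemma \ref{l: edge}, each $g$ restricts to zero or an edge, and the identity $\sum g^2 = \sum f^2$ fixes the multiplicities.
\end{proof}

\subsection{Changemakers on a lattice.}

\begin{defin}\label{d: changemaker}
A functional $s$ on a lattice is a {\em changemaker} if, for every characteristic $c$ and every $\lambda$, the values of $s$ on $\{x : F_c(x) \leq \lambda\}$ form an interval of integers.
\end{defin}

For $\Z^n$, $c = (1,\dots,1)$, and $\lambda = 0$, this is Greene's condition on subset sums. For surjective $s$, define the {\em profile}
\[ P_c(k) = \min\{F_c(x) : s(x)=k\}. \]
Then $s$ is a changemaker if and only if no profile has a {\em peak}, that is, integers $k_1<k<k_2$ with $P_c(k) > \max\{P_c(k_1),P_c(k_2)\}$. Subtracting $2js$ from $c$ adds $2jk$ to the profile. We call this {\em tilting}.

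\begin{prop}\label{p: floer}
Let $X_0$ be sharp, and let $X$ be a positive definite manifold obtained by attaching a 2-handle to $X_0$. Suppose that $Y_0 = \del X_0$ and $Y = \del X$ are L-spaces. Then the surjection $m : H_2(X) \to \Z$ with kernel $H_2(X_0)$ is a changemaker.
\end{prop}

The proof reads the mapping cone in the usual way for L-space surgeries (cf. \cite{rr}).

\begin{proof}
Let $W$ be the trace of the surgery. Fix $c$, restricting to $\ft$ on $Y$. The extensions of $\ft$ over $W$ form a sequence $\fs_k$, where $\fs_k$ is the restriction of $c-2x$ for any $x$ with $m(x)=k$. Define integers $J_k \geq 0$ by
\[ d(Y_0,\fs_k) + \tfrac14(c_1(\fs_k)^2-1) = d(Y,\ft)+2J_k. \]
Since $X_0$ is sharp, the left side is the minimum of $\frac14(|c-2x|^2-b_2(X))$ over $m(x)=k$. Hence $P_c(k) - 2J_k$ is constant.

By the surgery formula \cite[Theorem 6.1]{os:rational} (see \cite{hl} for the gradings), $HF^+(Y,\ft)$ is the homology of a mapping cone $\bigoplus A_k \to \bigoplus B_k$. Here $B_k$ is $CF^+(Y_0,\fs_k)$ with grading shifted by $\frac14(c_1(\fs_k)^2-5)$. The complex $A_k$ maps to $B_k$ and $B_{k+1}$ by $U$-equivariant maps of degree $-1$, which are isomorphisms in high degrees. Each $A_k$ computes $HF^+$ of a large surgery in some spin$^c$ structure \cite[Theorem 4.1]{os:rational}. Because $W$ is positive definite, raising the framing by one adds $|H_1(Y_0)|$ to the order of first homology, so all larger surgeries are L-spaces \cite[Proposition 2.1]{os:lens}.

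Thus $H_*(A_k)$ and $H_*(B_k)$ are single towers, and the two maps are $U^{V_k}$ and $U^{H_k}$ with $V_k,H_k \geq 0$. The towers begin in degrees $d(Y,\ft)+2M_k$ and $d(Y,\ft)+2J_k-1$, where
\[ M_k = J_k-V_k = J_{k+1}-H_k. \]
Let $\Gamma_j$ be the possibly disconnected graph with a vertex $k$ whenever $M_k \leq j$, and an edge from $k-1$ to $k$ whenever $J_k \leq j$. The rank of $HF^+(Y,\ft)$ in degree $d(Y,\ft)+2j$ is the number of components of $\Gamma_j$. So $\Gamma_j$ is empty for $j<0$, and is non-empty and connected for $j \geq 0$. In particular, $\{k : J_k \leq j\}$ is an interval.
\end{proof}

A crossing change gives a surgery of distance two, which we record as follows. Let $X'$ be sharp with L-space boundary $Y'$. Attach 2-handles along a framed knot $\kappa \subset Y'$ and a $+2$-framed meridian of $\kappa$, and suppose that the result $X$ is positive definite with L-space boundary. Let $\rho \in H_2(X)$ be the class of the second handle, so $|\rho|^2=2$. Let $m(x)$ be the multiplicity of the first handle in $x$. Then
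\[ w(x) := \tfrac12(m(x)+\rho\cdot x) \]
is an integer, $m(\rho)=0$, and $H_2(X') = \ker m \cap \rho^\perp$.

\begin{prop}\label{p: half}
In this situation $m$ is a changemaker. If $X$ is not sharp, then $|w(e)| \leq 1$ for every unit vector $e \in H_2(X)$ orthogonal to $\rho$.
\end{prop}

\begin{proof}
Attach the meridional handle first. This gives a sharp manifold $X_0$ with boundary $Y' \# \RP^3$, in which $\kappa$ becomes its connected sum with a Heegaard core $O \subset \RP^3$. Proposition \ref{p: floer} gives the first assertion. We keep the notation of its proof.

Suppose that $V_k,H_k>0$. Then $k$ is an isolated vertex of $\Gamma_{M_k}$, so $\Gamma_0 = \{k\}$ and $M_k=0$. The first $\Gamma_j$ that has an edge has one at $k$. Therefore $J$ attains its minimum at $k$ if $V_k \leq H_k$, and at $k+1$ otherwise. If $X$ is not sharp, then some $\ft$ has all $J_k>0$, and the single vertex of $\Gamma_0$ does have $V_k,H_k>0$.

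The knot Floer complex of $O$ has two generators and no differential. Their relative spin$^c$ structures differ by a generator $b$ of $H_1(\RP^3 - O) \cong \Z$. By the K\"unneth formula \cite[Section 5]{os:rational}, the pair $(V_k,H_k)$ therefore occurs again in the cone that contains $\fs_k \pm b$, at that position, for one choice of sign. It follows that there is a spin$^c$ structure $\fs$ on $W$ such that $\fs$ and $\fs+b$ each minimize $J$ in their own sequence.

The class $b$ generates the infinite cyclic kernel of $H^2(W) \to H^2(Y')$. So does the restriction of $w$, because $w$ and $\rho$ span the annihilator of $H_2(X')$ and $\rho$ restricts to zero. Extend $\fs$ and $\fs + b$ over $X_0$ by short covectors that agree on $X'$. We obtain two short covectors on $X$ whose difference is $\pm 2w$ plus a multiple of $\rho$. A short covector takes the value $\pm1$ on a unit vector, so $|w(e)| \le 1$.
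\end{proof}

\section{Simplifying almost alternating diagrams}\label{s: almost}

Let $G$ be a plane graph with a non-loop edge $e=uv$. Let $D(G,e)$ be the alternating diagram of $G$ with the crossing $e$ changed. Put $R = G-e$ and $s(x) = x(u)-x(v)$. The Goeritz form of $D(G,e)$ is
\[ Q(x) = \sum_{f \in R} f(x)^2 - s(x)^2. \]
Call $(G,e)$ {\em admissible} if $Q$ is isometric to the cut lattice of some graph and $s$ is a changemaker for $Q$. Then $Q$ is positive definite, so $R$ is connected.

\begin{prop}\label{p: reduce}
If $(G,e)$ is admissible, then flypes, overturns, and one Reidemeister II move convert $D(G,e)$ into a connected alternating diagram with cut lattice $Q$.
\end{prop}

We begin by translating \eqref{e: overturn} into graphs. On its left side, the crossings $t_2,t_4,t_3,t_2$ are edges $ua$, $ub$, $e$, $av$, and $\{a,b\}$ separates $u$ from $v$ in $R$. We allow $a=b$. The move deletes these four edges, and reattaches the part of the graph inside $N$ with $a$ and $b$ interchanged. It then adds edges $ab$ and $uv$, and a dealternator $bv$.

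\begin{lem}\label{l: invariance}
Flypes and overturns preserve admissibility and the isometry type of $Q$.
\end{lem}

\begin{proof}
A flype is a 2-isomorphism of $G$ fixing $e$, so it preserves the pair $(Q,s)$. For an overturn, substitute $x(a)+x(b)-x(z)$ for $x(z)$ at every vertex $z \neq a,b$ in $N$, including $u$. This is an isometry between the two forms. To see this, denote values by the names of their vertices and use the identity
\[ (u-a)^2+(u-b)^2+(a-v)^2-(u-v)^2 = (a+b-u-v)^2+(a-b)^2-(b-v)^2. \]

It remains to show that $x(b)-x(v)$ is a changemaker. Let $\Omega$ be a sublevel set of some $F_c$. It suffices to join any two points $x,y \in \Omega$ by steps $\pm 1_S$ within $\Omega$. Since $s(\Omega)$ is an interval, we may assume that $|s(x)-s(y)| \le 1$. By \eqref{e: midpoint}, $F_c(x')+F_c(y') \leq F_c(x)+F_c(y)$. So one of $x',y'$ lies in $\Omega$, and its $s$-value is $s(x)$ or $s(y)$. We conclude by induction on $\max(x-y)-\min(x-y)$.
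\end{proof}

The changemaker condition has the following consequence, which resembles Artin's criterion for rational singularities (cf. \cite{nemethi}).

\begin{lem}\label{l: artin}
If $(G,e)$ is admissible, then every potential with $s(x) \geq 1$ satisfies
\begin{equation}\label{e: artin}
\sum_{f \in R} \binom{|f(x)|}{2} \geq \binom{s(x)-1}{2}.
\end{equation}
\end{lem}

\begin{proof}
Orient $R$ so that all $f(x) \geq 0$. The covector $c = \sum_{f \in R} f - 3s$ is characteristic for $Q$, and
\[ F_c(y) = \sum_{f \in R} f(y)(f(y)-1) - s(y)(s(y)-3). \]
The set $\{F_c \leq 0\}$ contains $0$ and has no point with $s=1$. Hence it has no point with $s \geq 1$. So $F_c(x) \geq 2$, which is \eqref{e: artin}.
\end{proof}

Next we use the hypothesis that $Q$ is a cut lattice. It enters through the minimal norms of classes modulo 2, the {\em vonorms} of Conway-Sloane \cite{cs}. Let $W_1,W_2,W_3$ be disjoint sets of vertices whose union omits $u$ and $v$ and contains every neighbor of $u$ in $R$. A path from $u$ to $v$ in $R$ has {\em type} $i$ if it leaves $u$, runs for a while in $W_i$, and then avoids $W_1 \cup W_2 \cup W_3$.

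\begin{lem}\label{l: paths}
Suppose that for each $i$ there are three edge-disjoint paths, all having a type, and one having type $i$. Then $(G,e)$ is not admissible.
\end{lem}

\begin{proof}
Suppose that it is. For a set of vertices $S$, let $\nu(S)$ be the minimum of $Q(x)$ over $x \equiv 1_S \pmod 2$, and let $\delta S$ be the set of edges of $R$ with exactly one end in $S$.

We claim that if three edge-disjoint paths from $u$ to $v$ together contain $\ell$ edges of $\delta S$, then
\begin{equation}\label{e: vonorm}
0 \le Q(1_S) - \nu(S) \leq 4\max\{0, \lfloor \ell/2 \rfloor - 2\}.
\end{equation}
Take $x \equiv 1_S$, with sign chosen so that $n := s(x) \geq 0$. Then $n \equiv \ell \pmod 2$, and
\[ \tfrac14(Q(x)-Q(1_S)) = \sum_{f \in R} \lfloor f(x)^2/4 \rfloor - \lfloor n^2/4 \rfloor. \]
This is non-negative if $n \leq 1$, so let $n \geq 2$. For an integer $t \geq 0$ with $p = \lceil t/2 \rceil$ and $q = \lfloor t/2 \rfloor$, we have
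\[ \lfloor t^2/4 \rfloor = \tbinom p2+\tbinom q2+q, \qquad \text{and} \qquad \lfloor t^2/4 \rfloor = \tbinom{p-1}2+\tbinom{q-1}2+q+t-2 \ \text{ if } t \ge 2. \]
Use the first identity with $t=|f(x)|$ and the second with $t=n$, and apply \eqref{e: artin} to $\lceil x/2 \rceil$ and $\lfloor x/2 \rfloor$. This gives
\[ \tfrac14(Q(x)-Q(1_S)) \geq \sum_{f \in R} \lfloor |f(x)|/2 \rfloor - \lfloor n/2 \rfloor - n + 2. \]
The three paths contribute at least $(3n-\ell)/2$ to the sum, so the right side is at least $2-\lfloor \ell/2 \rfloor$. This proves \eqref{e: vonorm}.

Now let $S$ run over the sixteen unions of the sets $\{u\},W_1,W_2,W_3$. If $u \in S$, then each path with a type meets $\delta S$ once, so $\ell=3$. If $S$ omits $u$ and some $W_i$, then the $i$-th triple has $\ell \leq 4$. In these fifteen cases $\nu(S) = Q(1_S)$. For $S = W_1 \cup W_2 \cup W_3$ we have $\ell=6$. The potential equal to $1$ at $u$, $0$ on $S$, and $-1$ elsewhere then shows that $\nu(S) = Q(1_S)-4$. Therefore
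\[ \sum_S (Q(1_S)-\nu(S)) = 4. \]

On the other hand, any functional is odd on exactly $0$ or $8$ of the sixteen potentials $1_S$. The number $Q(1_S)$ counts the edges of $R$ that are odd on $1_S$, less one if $s$ is odd. Since $Q \cong \cC(H)$ for some graph $H$, the number $\nu(S)$ counts the edges of $H$ that are odd on $1_S$. So the sum is divisible by $8$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p: reduce}]
If $R$ has an edge $f=uv$, then flype it next to $e$ and cancel the two crossings. The resulting Tait graph $R-f$ has form $Q$, and is connected because $Q$ is definite. So assume that $u$ and $v$ are not adjacent in $R$. By Lemma \ref{l: invariance} and induction on the number of crossings, it suffices to find an overturn after flypes.

By \eqref{e: artin}, no potential with $s=3$ is gentle on $R$. Hence $u$ and $v$ have a common neighbor $a$. Fix edges $f_1=ua$ and $f_2=av$. We note that
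\begin{itemize}
\item[$(*)$] if $R-a$ has no path of length at most 3 from $u$ to $v$, then $f_1$ or $f_2$ has a parallel edge.
\end{itemize}
For otherwise the values $4,2,0$ at $u,a,v$ extend to a potential that is gentle on $R - \{f_1,f_2\}$, and \eqref{e: artin} reads $2 \geq 3$.

We claim that after a flype, and possibly exchanging $u$ and $v$, there is an edge $f_3=ub$, different from $f_1$, such that $\{a,b\}$ separates $u$ from $v$ in $R$.

If $a$ alone separates them, then $(*)$ gives the claim with $b=a$. Assume that it does not. There are no three internally disjoint paths from $u$ to $v$. Otherwise Lemma \ref{l: paths} would apply to their interiors, with all other vertices apart from $u$ and $v$ added to $W_1$. By Menger's theorem, some vertex separates $u$ from $v$ in $R-a$. The claim holds if one such vertex is adjacent to $u$ or $v$, so assume that none is.

Suppose that at most two edges separate $u$ from $v$ in $R$. One of them is $f_1$ or $f_2$, say $f_1$, and the other is an edge $f$ of $R-a$. The part of $R$ between $u$ and $f$ is a two-terminal subgraph in series with $f$. A flype moves $f$ to $u$, and the claim holds with $f_3=f$.

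Otherwise there are three edge-disjoint paths from $u$ to $v$, and we derive a contradiction. By $(*)$ and symmetry, $f_1$ has a parallel edge. Let $b$ be the separating vertex of $R-a$ closest to $u$, and let $T$ be the component of $R-\{a,b\}$ containing $u$. By Menger's theorem, there are two internally disjoint paths $\pi_1,\pi_2$ from $u$ to $b$ through $T$. Let $W_2$ be the interior of $\pi_2$, let $W_1 = T-W_2-\{u\}$, and let $W_3=\{a\}$.

The graph $R-T$ contains three edge-disjoint paths from the set $\{a,b\}$ to $v$ that do not return to this set. We may arrange that at least one starts at each of $a$ and $b$: begin with $f_2$ and a path from $b$ that avoids $a$, and augment this flow. If two start at $b$, extend the three back to $u$ by $\pi_1$, $\pi_2$ and $f_1$. If two start at $a$, extend them by the two edges $ua$ and either one of $\pi_1,\pi_2$. Both cases contradict Lemma \ref{l: paths}. This proves the claim.

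Finally, consider the disk bounded by the triangle $\{e,f_1,f_2\}$ that does not contain $f_3$. Since $\{a,b\}$ separates $u$ from $v$, everything inside it is attached along $\{u,a\}$ or along $\{a,v\}$. After flyping $f_1$ and $f_2$, the triangle is a face. The other face at $e$ meets $b$, because its boundary joins $u$ to $v$ in $R$ and can meet $a$ only if $a$ alone separates them. A flype then makes $f_3$ follow $e$ on that face. The diagram is now the left side of \eqref{e: overturn}, where $N$ consists of the rest of the side of $\{a,b\}$ that contains $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t: almost}]
The moves are isotopies, which gives one direction. Conversely, let $D(G,e)$ represent a non-split alternating link $L$. We may assume that $e$ is not nugatory. We have $\det Q = \det \cC(R) - \det \cC(G/e)$, and this is non-zero because $\det L \neq 0$. Reflecting the diagram exchanges the two terms, so we may take $\det Q>0$. Then $Q$ is positive definite.

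Use the Kirby diagram for $\Sigma(L)$ with one 2-handle for each vertex other than $v$. It presents a manifold $X$ with form $Q$. Omitting the handle of $u$ gives $X(G/e)$, so $s$ is a changemaker by Proposition \ref{p: floer}.

Raising the framing of this handle by one gives $X(R)$. The boundaries of $X$, $X(R)$ and $X(G/e)$ are L-spaces in an exact triangle, and the middle rank is the sum of the other two. Hence $\widehat{HF}(\del X) \to \widehat{HF}(\del X(R))$ is injective. So every spin$^c$ structure on $\del X$ extends over this cobordism with grading shift equal to the difference of the correction terms. Attaching the reversed cobordism to $X(R)$ yields $X \# \mathbb{CP}^2$, which is therefore sharp.

By Lemma \ref{l: standard} and \eqref{e: standard}, $Q \oplus \Z \cong \cC(G_0) \oplus \Z^r$, where $G_0$ is the Tait graph of a reduced alternating diagram of $L$. Since $\cC(G_0)$ has no unit vector, $Q \cong \cC(G_0) \oplus \Z^{r-1}$. This is the cut lattice of $G_0$ with pendant edges attached. Thus $(G,e)$ is admissible, and Proposition \ref{p: reduce} applies.
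\end{proof}

\section{Locating the crossing}\label{s: crossing}

Let $K$ and $K'$ be alternating knots that are not mutants, and let $G$ and $G'$ be the Tait graphs of any reduced alternating diagrams. Suppose that mutants of $K$ and $K'$ differ by a crossing change.

Mutation preserves the branched double-cover. So, by the Montesinos trick, $\Sigma(K')$ and $\Sigma(K)$ are fillings of one manifold $M$ along slopes $\beta$ and $\alpha$ at distance two. Orient the slopes so that a generator of $H^1(M)$ is positive on both, and put $\gamma = (\alpha+\beta)/2$. Since $\beta\cdot\gamma = \gamma\cdot\alpha = \pm 1$, the traces of the surgeries $M(\beta) \to M(\gamma) \to M(\alpha)$ are definite of the same sign. After reflecting both knots if necessary, this sign is positive. The second handle is attached along a $+2$-framed meridian of the first.

Attach both handles to $X' = X(G')$. We obtain $X$, $\rho$, $m$ and $w$ as in Proposition \ref{p: half}. Capping off with $X(G^*)$ gives
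\begin{equation}\label{e: embedding}
\cC(G^*) \oplus \cC(G') \oplus \Z\rho \subset \Z^N, \qquad N = \rk \cC(G^*) + \rk \cC(G') + 2.
\end{equation}

\begin{prop}\label{p: visible}
Suppose that $\cC(G^*) \subset \Z^N$ is standard. Then one of the following holds:
\begin{enumerate}
\item changing some crossing of $G'$ produces a mutant of $K$;
\item changing some crossing of $G$ produces a mutant of $K'$, and $c(K') < c(K)$;
\item mutants of $K$ and $K'$ have reduced alternating diagrams that differ by rotating a clasp.
\end{enumerate}
\end{prop}

The first case rests on the following lemma.

\begin{lem}\label{l: descend}
Let $s \ne 0$ be a functional on a lattice with form $Q$. Suppose that the form $Q+2s^2$ is that of $\cC(G')$, and that $m(x,x_1,x_2) = x_1+x_2-2s(x)$ is a changemaker on $Q \oplus \Z^2$. Then $s$ is an edge of $G'$ and a changemaker for $Q$.
\end{lem}

\begin{proof}
For $c$ characteristic for $Q$, the profile of $m$ for the covector $(c,1,1)$ takes at $n+1$ the value
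\[ \Phi_c(n) = \min_x \left( F_c(x) + 2\lfloor (n+2s(x))^2/4 \rfloor \right). \]
By tilting, no function $\Phi_c(n)+2jn$ has a peak.

Suppose that $x$ is gentle on $G'$ and $s(x) \geq 2$. Orient $G'$ so that all $f(x) \geq 0$, and let $c = \sum f$. Then $E := F_c+2s^2 = \sum f(f-1)$ is non-negative and vanishes at $0$ and $x$. We have $\Phi_c(0) = \min E = 0$ and $\Phi_c(\pm1) = \min (E \pm 2s)$. Thus $\Phi_c(-1) \leq -4$ and $\Phi_c(1) \leq 0$, so $\Phi_c(n)-2n$ has a peak at $0$. This contradiction and Lemma \ref{l: edge} show that $s$ is an edge.

Now let $P_c$ be a profile of $s$, and put $D(k) = \frac12(P_c(k+1)-P_c(k))$. Applying \eqref{e: midpoint} in $G'$ to minimizers with $s = k \pm 1$ shows that $P_c(k)+2k^2$ is convex. Equivalently, $D(k+1) \geq D(k)-2$.

If $P_c$ has a peak, then $D(i) \geq D(j)+2$ for some $i<j$. Choose $j-i$ minimal, and tilt so that $D(i)=1$. Then $D(k)=0$ for $i<k<j$, and $D(j) \leq -1$. Hence $P_c(i+1)$ exceeds both $P_c(i)$ and $P_c(j+1)$. Next,
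\[ \Phi_c(-2k) = \min_l \, (P_c(k+l)+2l^2) \leq P_c(k). \]
Equality holds for $k=i+1$, because the function of $l$ is convex, $D(i)=1$, and $D(i+1) \geq -1$. So $\Phi_c$ has a peak, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p: visible}]
By \eqref{e: standard}, $H_2(X) = \cC(G) \oplus \Z^r$. The lattice $\cC(G)$ has no unit vector, so $\rho$ lies in one of the two summands.

\smallskip
\noindent {\em Case 1: $\rho \in \Z^r$.} Write $H_2(X) = Q \oplus \Z^2$, with $Q = \cC(G) \oplus \Z^{r-2}$ and $\rho = (0,1,-1)$. Since $m(\rho)=0$ and $m \equiv \rho \pmod 2$, we have $m = k(x_1+x_2)-2s(x)$ for an odd integer $k$ and a functional $s$ on $Q$. We may take $k>0$.

For a covector $(c,1,1)$, the minimum set of $F$ has the form $\Omega \times \{0,1\}^2$. On it, the largest value of $m$ is even and exceeds the largest odd value by $k$. As $m$ is a changemaker, $k=1$.

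Now $\cC(G') = \ker m \cap \rho^\perp = \{x_1=x_2=s(x)\}$ has the form $Q+2s^2$. We have $s \neq 0$ by Theorem \ref{t: mutation}, since $K$ and $K'$ are not mutants. By Lemma \ref{l: descend}, $s$ is an edge $e$ of $G'$ and a changemaker for $Q$. The Goeritz form of $D(G',e)$ is $Q$, which is a cut lattice. So $(G',e)$ is admissible. By Proposition \ref{p: reduce} and Theorem \ref{t: mutation}, $D(G',e)$ represents a mutant of $K$.

\smallskip
\noindent {\em Case 2: $\rho \in \cC(G)$.} Then $\rho$ is supported on a cut $\{e_1,e_2\}$ of $G$. Regard $H_2(X)$ as the cut lattice of $G$ with pendant edges attached. For every orientation, $m$ takes an interval of values on
\[ \Omega = \{x : f(x) \in \{0,1\} \text{ for all } f\}. \]

Let $C$ be a cycle through $e_1$, and hence through $e_2$, and let $z$ be a vertex off $C$. Orient $C$ cyclically, and orient all edges at $z$ toward $z$. Each $x \in \Omega$ is constant on $C$, so $\rho\cdot x=0$ and $m(x)$ is even. Thus $m$ vanishes on $\Omega$, and in particular $m(1_z)=0$. So $m(x)$ depends only on the values of $x$ at the vertices that lie on every cycle through $e_1$.

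These vertices divide the block of $G$ containing $e_1$ into a ring of two-terminal subgraphs $B_j$, among them $B_1=e_1$ and $B_2=e_2$. The other blocks give orthogonal summands on which $m$ and $\rho$ vanish, and we suppress them. Let $y_j$ be the change of potential across $B_j$, going around the ring. Then $\sum y_j=0$, $\rho \cdot x = y_1-y_2$, and $m = \sum m_jy_j$. Since $m(\rho)=0$, we may normalize $m_1=m_2=0$. Since $m \equiv \rho \pmod 2$, every other $m_j$ is odd.

Fix $j \neq 1,2$. Orient $C$ cyclically, except that all edges of $B_j$ at its first terminal point against the direction of the ring. If $x \in \Omega$ is not constant on $C$, then it takes the value 1 on the reversed edge of $C$ and on exactly one other. So $m(x)$ is $0$ or $m_i-m_j$ for some $i$. The only odd value is $-m_j$, and it is attained by the cut consisting of $e_1$ and the reversed edges. An interval containing $0$ and exactly one odd number $-m_j$ has $m_j = \pm 1$.

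Let $R_\pm$ be the series connection of the $B_j$ with $m_j = \pm1$, and let $y_\pm$ be the total change of potential across it. Then
\[ \cC(G') = \ker m \cap \rho^\perp = \{ y_+ = y_- = -y_1 = -y_2 \}. \]
If $R_+$ or $R_-$ is empty, then this is $\cC(G/\{e_1,e_2\})$. That graph results from changing the crossing $e_1$ and cancelling it against $e_2$ after a flype, so (2) holds by Theorem \ref{t: mutation}. Otherwise $\cC(G')$ is the cut lattice of the parallel connection of $R_+,e_1,e_2,R_-$, while $\cC(G)$ is that of the ring formed by the same four graphs. The two diagrams are reduced and differ by rotating the clasp $\{e_1,e_2\}$. So (3) holds, again by Theorem \ref{t: mutation}.
\end{proof}

It remains to show that the embedding is standard under each set of hypotheses.

\begin{proof}[Proof of Theorem \ref{t: main}]
The hypotheses give $c(K')>c(K)$. So the knots are not mutants, and only case (1) of Proposition \ref{p: visible} can occur. Suppose that the embedding is not standard. Then $\cC(G^*) \neq 0$, and $X$ is not sharp by Lemma \ref{l: standard}.

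The vectors $1_z \in \cC(G^*)$ sum to zero, and their norms sum to $2c(K)$. Hence at most $c(K)$ coordinates of $\Z^N$ are non-zero on $\cC(G^*)$. Let $e_1,\dots,e_r$ be the coordinate vectors orthogonal to both $\cC(G^*)$ and $\rho$. Then $r \geq N-c(K)-2$, so \eqref{e: embedding} gives
\begin{equation}\label{e: rank}
\rk \cC(G') + 1 - r \leq c(K).
\end{equation}
Proposition \ref{p: half} gives $|w(e_i)| \leq 1$, and $w(e_i) \neq 0$ because $\cC(G')$ has no unit vector. Choose signs so that all $w(e_i)=1$.

The vectors $e_1-e_i$, $i \geq 2$, then lie in $\cC(G')$. They have norm 2, so each is supported on a cut with two edges. They are independent and pairwise non-orthogonal. So if $r \geq 2$, then $G'$ has $r$ edges, any two of which form a cut. Delete these edges, which all lie in one twist class. If $r \leq 1$, delete nothing.

By \eqref{e: rank}, a spanning forest of the remaining planar graph has at most $c(K)$ edges. By Euler's formula, that graph has at most $3c(K)-2$ classes of parallel edges. Therefore $\tw(K') \leq 3c(K)-1$, a contradiction.
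\end{proof}

\begin{proof}[Proof of Theorem \ref{t: special}]
Sufficiency follows from \eqref{e: clasp}. For necessity we apply Proposition \ref{p: visible}. Turning the cobordism upside down exchanges the roles of $\cC(G^*)$ and $\cC(G')$, and replaces $(K,K')$ by the mirror images of $(K',K)$. So it suffices to show that one of these two lattices is standardly embedded.

Both lattices have odd determinant. Hence so does their rank two orthogonal complement, and the sum of the three has odd index in $\Z^N$. Let $c_0 \in \cC(G^*)$ and $c_1 \in \cC(G')$ be any short characteristic vectors; they represent the spin structures. The complement contains $\rho$, so one of $0,\rho$ is characteristic for it. Call this vector $c_2$. Then $c = c_0+c_1+c_2$ is characteristic for $\Z^N$.

For an alternating knot, the correction term of the spin structure is $-\sigma/4$, where $\sigma$ is the signature \cite[Theorem 1.2]{mo}. The signature is invariant under mutation and moves by at most 2 under a crossing change. Thus
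\[ 0 \leq |c|^2-N \leq |\sigma(K)-\sigma(K')| + |c_2|^2-2 \leq 2. \]
As $|c|^2-N$ is divisible by 8, we may take $c = (1,\dots,1)$.

Suppose that $G^*$ is bipartite, with parts $A$ and $B$. We may choose $c_0=1_A$. For $z \in A$ we then have $c\cdot 1_z = |1_z|^2$, so $1_z \in \{0,1\}^N$. Likewise $1_z \in \{0,-1\}^N$ for $z \in B$. Vectors from the same part are orthogonal, and all of them sum to zero. So each coordinate is zero or an edge, and the embedding is standard (compare the use of spin structures in \cite{mp}). The same argument applies if $G'$ is bipartite.

If both knots are special and neither $G^*$ nor $G'$ is bipartite, then their duals are. Both lattices are then even, so $c_0=c_1=0$ and $N = |c_2|^2 \leq 2$. This makes both knots trivial, which is excluded.

Finally, let $K$ be a $(2,n)$-torus knot or the figure-eight knot, with $G^*$ not bipartite. Then $\cC(G^*)$ is the root lattice $A_{n-1}$ with $n$ odd, or it has Gram matrix $\left(\begin{smallmatrix} 2 & -1 \\ -1 & 3 \end{smallmatrix}\right)$. Up to signed permutations, the first embeds in $\Z^N$ only by the vectors $e_i-e_{i+1}$, and the second only by $e_1-e_2$ and $e_2+e_3+e_4$. These embeddings are standard.
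\end{proof}

\section{Concluding remarks}\label{s: conclusion}

\subsection{The remaining pairs.}
The hypotheses of Theorems \ref{t: main} and \ref{t: special} are needed only to make an embedding in \eqref{e: embedding} standard. Any pair of non-mutant alternating knots that violates the conclusion of Theorem \ref{t: special} must therefore have both embeddings non-standard. It must also satisfy $\tw(K')<3c(K)$ and $\tw(K)<3c(K')$. We have not excluded such pairs, and we know of none.

\subsection{Mutation.}
The argument sees $K$ and $K'$ only through their branched double-covers, so it cannot tell which mutant of $K$ the crossing change produces. It would be interesting to know when ``a mutant of $K$'' can be replaced by ``$K$'' in Theorem \ref{t: main}. Theorem \ref{t: almost} has no such ambiguity, since its moves are isotopies.

\end{document}
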